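\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,cite}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{{\mathscr R}}
\newcommand{\LL}{{\mathscr L}}
\newcommand{\EE}{{\mathscr E}}
\newcommand{\GG}{{\mathscr G}}
\newcommand{\VV}{{\mathscr V}}
\newcommand{\DD}{{\mathscr D}}
\newcommand{\CC}{{\mathscr C}}
\newcommand{\KK}{{\mathscr K}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Scal}{\operatorname{Scal}}
\renewcommand{\div}{\operatorname{div}}

\title{Infinitely many nodal solutions of the Yamabe equation in high dimensions}
\author{Claude}
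\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Yamabe equation has infinitely many sign-changing solutions on every closed manifold of positive Yamabe type and dimension at least ten whose Weyl tensor has no zeros, hence for a generic metric of this type. In dimension ten it is enough that the Weyl tensor does not vanish identically.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$ and of positive Yamabe type, which means that $L_g=-\Delta_g+\frac{n-2}{4(n-1)}\Scal_g$ is coercive. By the work of Yamabe, Trudinger, Aubin and Schoen, see \cite{LP}, the equation
\begin{equation}\label{yamabe}
L_gu=|u|^{\frac4{n-2}}u\qquad\text{in $M$}
\end{equation}
has a positive solution of least energy. On the round sphere Ding \cite{ding} found infinitely many sign-changing solutions in 1986. Later del Pino, Musso, Pacard and Pistoia \cite{DMPP} constructed the \emph{crown} solutions, which consist of a positive bubble and of $k$ negative bubbles along a great circle; see also \cite{MW,FP,LS}. These constructions, like the multiplicity theorems of Clapp and Fern\'andez \cite{CF} on other manifolds, depend on symmetries.

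Without symmetries, the existence and the multiplicity of sign-changing solutions are recorded as open problems in \cite{CPT} and \cite{FP}. Ammann and Humbert \cite{AH} obtained one pair of such solutions when $n\geq11$ and $g$ is not locally conformally flat. Clapp, Pistoia and Tavares \cite{CPT} obtained one pair for $n=10$, provided that the Weyl tensor $W$ satisfies $\Scal_g^2<\frac5{28}|W|^2$ everywhere. These solutions have least energy among the sign-changing ones. Premoselli and V\'etois \cite{PV2} showed that the corresponding minimization problem has no solution near the round sphere if $n\leq10$.
\vskip2pt
\noindent
We prove the following multiplicity result, in which no symmetry and no nondegeneracy of any solution is assumed.

\begin{theorem}\label{mainthm}
Let $(M,g)$ be of positive Yamabe type. Assume either that $n=10$ and $g$ is not locally conformally flat, or that $n\geq11$ and $W$ has no zeros. Then \eqref{yamabe} has a sequence of sign-changing solutions $u_k$ with $\int_M|u_k|^{2n/(n-2)}\,dv_g\to\infty$.
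\end{theorem}

\noindent
The bundle of Weyl tensors has rank larger than $n$. By jet transversality, the metrics for which $W$ has no zeros form an open dense set. Thus Theorem~\ref{mainthm} settles the multiplicity problem for generic metrics in every dimension $n\geq10$. In dimension ten it settles both problems for all metrics which are not locally conformally flat. We do not treat the locally conformally flat case, the dimensions $n\leq9$, or the case where $n\geq11$ and $W$ has a zero.

Let us describe the proof. In the method of Coron \cite{coron}, as carried out for the fractional Laplacian by Secchi, Shioji and Squassina \cite{SSS}, one estimates the energy of a family of truncated bubbles uniformly in the parameters. If there were no solution, a descending flow would then retract the family in a way which degree theory forbids. Our proof ends with a similar argument, after a finite dimensional reduction around truncated crowns. Their energy is far above the levels at which compactness is available, so the flow has to be confined by estimates on the derivatives of the energy. A crown with $k$ negative bubbles behaves like a string under tension, with energy of order $\eta\simeq k^{3-n}$. If it is placed at $x\in M$ with size $\mu$, its energy changes by
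\[
-c_1\eta\mu^2K-c_2|W(x)|^2\mu^4,\qquad c_1,c_2>0,
\]
where $K$ is the sectional curvature of $W(x)$ in the plane of the crown. For $K<0$ the two terms balance at $\mu^2\simeq\eta$. This provides a small parameter although the equation has none. For $n=10$ the attraction of a positive solution is also of order $\mu^4$, and it keeps the crown away from the zeros of $W$.

A term which is linear in $W$ was found for sign-changing bubbles by Premoselli and Robert \cite{PR}, in the study of perturbed equations. The competition between $W$ and a positive solution in dimension ten appears in \cite{CPT,PV1}. The Fourier analysis in Lemma~\ref{hess} is in the spirit of Musso and Wei \cite{MW}. The main difficulty is that the derivatives of the energy are needed up to $o(\eta^2)$, uniformly in $k$. They are computed in Proposition~\ref{deriv}, in a frame which moves with the crown.

\section{Preliminary results}

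\noindent
From now on $n\geq10$. We set
\[
\nu=\frac{n-2}2,\qquad p=\frac{n+2}{n-2}\leq\frac32,\qquad 2^*=p+1,\qquad q=\frac{2n}{n+2},\qquad f(u)=\frac{n(n-2)}4|u|^{p-1}u,
\]
and we solve the equivalent equation $L_gu=f(u)$. On $H^1(M)$ we use $\inp uv=\int uL_gv$, its norm $\|\cdot\|$, and
\[
I(u)=\frac12\|u\|^2-\int\hat f(u),\qquad \hat f(u)=\frac{uf(u)}{2^*}.
\]
On the unit sphere $(\S^n,g_0)\subset\R^{n+1}$ the same objects are denoted by $L_0$, $\|\cdot\|_0$ and $I_0$. The operator $G_0=L_0^{-1}$ has kernel $\beta^{-1}|\xi-\xi'|^{2-n}$, where $\beta=(n-2)|\S^{n-1}|$. The \emph{bubbles}
\[
U=a\,(m^2+|\cdot-\xi|^2)^{-\nu},\qquad a=\big(m\sqrt{4+m^2}\big)^\nu,\quad m>0,\quad \xi\in\S^n,
\]
and the constant $1$ solve $L_0U=f(U)$. We have $\int f(U)=\beta a(1+O(m^2|\log m|))$ as $m\to0$, and this may be differentiated in $\log a$. For a large integer $k$ we set
\[
\theta_j=\frac{2\pi j}k,\qquad \eps=\Big(\sum_{j=1}^{k-1}\big(2\sin\tfrac{\theta_j}2\big)^{2-n}\Big)^{-1}\simeq k^{2-n},\qquad \eta=k\eps,\qquad \rho=k^{-1/4},\qquad R=\log k.
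\]
We write $A\lesssim B$ for $A\leq CB$, and $A\lessapprox B$ for $A\leq CR^CB$. Constants do not depend on $k$, and all estimates are uniform in the parameters. We fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

Let $\gamma=\S^n\cap(\R^2\times\{0\})$. For $v=(\alpha_j,X_j)_{j\bmod k}$, where $\alpha_j\in\R$ and $X_j=(X_j',X_j'')\in\R\times\R^{n-1}$, we define
\[
|v|^2=\sum_j\big(\alpha_j^2+|X_j|^2+k^2|X_{j+1}-X_j|^2\big),\qquad a_j=\eps e^{\alpha_j},\qquad \xi_j=\Big(\sqrt{1-|X_j''|^2}\,e^{\mathrm i(\theta_j+X_j')},X_j''\Big),
\]
\[
H(v)=\sum_ja_j-\sum_{i<j}a_ia_j|\xi_i-\xi_j|^{2-n},\qquad \VV=\Big\{v:\ \sum_jX_j'=0,\ \sum_je^{\mathrm i\theta_j}X_j''=0\Big\}.
\]

\begin{lemma}\label{hess}
For small $|v|$ the gradient of $H|_\VV$ is $\eps(Av+O(|v|^2))$, where $A$ is a symmetric operator on $(\VV,|\cdot|)$ with $\|A\|+\|A^{-1}\|\lesssim1$.
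\end{lemma}
\begin{proof}
For $-k/2<j\leq k/2$, $j\ne0$, let $\pi_j=\eps|2\sin(\theta_j/2)|^{2-n}$. Then $\sum\pi_j=1$ and $2\pi_1\to(\sum_{j\geq1}j^{2-n})^{-1}>0.995$. The origin is a critical point of $H$, by symmetry and by the choice of $\eps$. The quotient $|\xi_{i+j}-\xi_i|/|2\sin(\theta_j/2)|$ is a smooth function of $X_i$ and $(X_{i+j}-X_i)/\theta_j$ near the origin, with uniform bounds. Since $\sum_i|X_{i+j}-X_i|^2/\theta_j^2\lesssim|v|^2$, the second and third differentials of $H/\eps$ are bounded for small $|v|$.

The Hessian at the origin splits into Fourier modes $e^{\mathrm il\theta_j}$, $|l|\leq k/2$, and it does not couple $X''$ with $(\alpha,X')$. On the mode $l$ the norm is equivalent to that given by $|\alpha|^2+(1+l^2)|X|^2$. Put
\[
s_j=\frac{\sin(l\theta_j/2)}{\sin(\theta_j/2)},\qquad C_j=\cos\frac{l\theta_j}2,\qquad c_j=\cos\frac{\theta_j}2 .
\]
Then $2|l|/\pi\leq|s_1|\leq|l|$ and $|s_j|\leq\frac\pi2|s_1|$. The quadratic part of $|\xi_i-\xi_j|^2$ in $X''$ is $(|X_i''|^2+|X_j''|^2)\cos\theta_{i-j}-2X_i''\cdot X_j''$. Hence the Hessian of $H/\eps$ acts on $X''$ by the factor $\nu\sum\pi_j(s_j^2-1)$. This equals $-\nu$ for $l=0$ and is at least $\nu(0.4\,l^2-1)$ for $|l|\geq2$. The modes $l=\pm1$ of $X''$ are absent from $\VV$.

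On $\alpha_j=\alpha e^{\mathrm il\theta_j}$, $X_j'=-\mathrm i x e^{\mathrm il\theta_j}$, the Hessian of $H/\eps$ is $k$ times
\[
|\alpha|^2-\frac12\sum_j\pi_j\big(|2C_j\alpha-2\nu c_js_jx|^2+2\nu s_j^2|x|^2\big).
\]
For $l=0$ we have $x=0$ in $\VV$, and this is $-|\alpha|^2$. For $l\neq0$ its matrix in the variables $(\alpha,2\nu s_1x)$ is $\sum\pi_jM_j$, where
\[
M_j=\begin{pmatrix}1-2C_j^2&C_jc_js_j/s_1\\ C_jc_js_j/s_1&-\frac12(c_j^2+\frac1{2\nu})s_j^2/s_1^2\end{pmatrix}.
\]
The entries of $M_1=M_{-1}$ are bounded by $1$ and those of $M_j$ by $1.6$. So the entries of $\sum\pi_jM_j-M_1$ are bounded by $0.013$. Since
\[
\det M_1=-\frac{c_1^2}2+\frac{2C_1^2-1}{4\nu}\leq-0.43,
\]
we get $\det\sum\pi_jM_j\leq-1/3$. The bound on $A^{-1}$ follows.
\end{proof}

\noindent
Let now $|v|<2\rho$. Let $U_j$, $1\le j\le k$, be the bubble with parameters $a_j,\xi_j$, so that $m_j\simeq k^{-2}$. We set
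\[
S=\sum_jU_j,\qquad S_i=S-U_i,\qquad\sigma=1-S,\qquad r_j=k^{-2}+|\cdot-\xi_j|,\qquad r=\min_jr_j .
\]
Then $U_j\simeq(kr_j)^{2-n}$, and the \emph{cores} $A_j=\{r_j\leq1/k\}$ are disjoint. Let $\Gamma=(kr)^{-4}$ on the cores and $\Gamma=(kr)^{3-n}$ elsewhere. We have $S\lesssim\Gamma$ off the cores and, by the choice of $\eps$,
\begin{equation}\label{balance}
|1-S_j|\lesssim\rho+kr\qquad\text{on $A_j$.}
\end{equation}
The integral of $\Gamma+S$ is $O(k^{-n})$ over a core, and $O(\eta s^3)$ over any ball of radius $s\geq1/k$. A dyadic summation gives
\begin{equation}\label{ints}
\int(\Gamma+S)\lesssim\eta,\qquad G_0\Gamma\lesssim(k^2r)^{-2}+k^{-2},\qquad \int_{\S^n\setminus A_i}(\Gamma+S)\,r_i^{1-n}\lesssim\frac1k .
\end{equation}
For $1\leq j\leq k$ and $1\le l\le n$ let $Z_{j,0}=\partial_{\alpha_j}U_j$ and $Z_{j,l}=m_j\partial_{X_j^l}U_j$. Let $Z_{0,0},\dots,Z_{0,n}$ be the coordinate functions of $\R^{n+1}$. For $0\le l\le n$ we define
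\[
b_{j,l}=\chi(|\cdot-\xi_j|/m_j)\,U_j^{p-1}Z_{j,l},\qquad b_{0,l}=\chi_0Z_{0,l},
\]
where $\chi_0\geq0$ is a fixed bump function near the south pole. Let $\mathscr H_0$ be the space of $\phi\in H^1(\S^n)$ with $\int\phi\,b_{j,l}=0$ for all $j\geq0$ and all $l$.

\begin{proposition}\label{crown}
There is $\phi_0\in\mathscr H_0$, depending continuously on $v$, such that $Q=\sigma+\phi_0$ solves $L_0Q-f(Q)=\sum c_{j,l}b_{j,l}$, with $|c_{j,l}|\lesssim\eps$ for $j\geq1$. It satisfies
\begin{equation}\label{phi0}
\|\phi_0\|_{L^\infty}\lesssim\rho,\qquad\|\phi_0\|_{L^1}\lesssim\eta,\qquad\|\phi_0\|_0^2\lesssim\rho\eta,\qquad \Big|f(Q)-f(1)+\sum_jf(U_j)\Big|\lesssim\Gamma+|\phi_0| .
\end{equation}
The form $I_0''(Q)$ is nondegenerate on $\mathscr H_0$, uniformly in $k$.
\end{proposition}
\begin{proof}
Suppose that continuous functions $\phi,\phi'$ satisfy
\begin{equation}\label{lin}
\phi=G_0\Big(f'(\sigma)\phi+\sum c_{j,l}b_{j,l}\Big)+\phi',\qquad\int\phi\,b_{j,l}=0\quad\text{for all $j,l$.}
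\end{equation}
We claim that
\begin{equation}\label{linest}
\|\phi\|_{L^\infty}+\max_l|c_{0,l}|+\eps^{-1}\max_{j\geq1,\,l}|c_{j,l}|\lesssim\|\phi'\|_{L^\infty}.
\end{equation}
Otherwise there is a sequence with $k\to\infty$ for which the left side equals $1$ and $\phi'\to0$ uniformly. We have $|f'(\sigma)-f'(1)|\lesssim\Gamma$ and $|G_0b_{j,l}|\lesssim U_j$ for $j\geq1$. So \eqref{ints} gives
\[
\phi=G_0\Big(f'(1)\phi+\sum_lc_{0,l}b_{0,l}\Big)+O\big((k^2r)^{-2}\big)+o(1).
\]
Along a subsequence the first term converges uniformly. Its limit $\phi_\infty$ is orthogonal to the $b_{0,l}$ and solves $(-\Delta-n)\phi_\infty=\sum c^\infty_{0,l}b_{0,l}$. The kernel of $-\Delta-n$ is spanned by the $Z_{0,l}$. Testing with them we get $c_{0,l}^\infty=0$, and then $\phi_\infty=0$. Hence $|\phi|\lesssim(k^2r)^{-2}+o(1)$.

Now take any sequence of indices $j\geq1$ and dilate by $1/m_j$ around $\xi_j$. A subsequence of $\phi$ converges locally uniformly on $\R^n$ to a function which is $O(|y|^{-2})$. It solves the equation linearized at the Euclidean bubble, with a right side given by the limits of $c_{j,l}/\eps$ and of the rescaled $b_{j,l}$. By iterating the Newtonian potential, it is $O(|y|^{2-n})$ and has finite energy. The finite energy kernel of the linearized operator is spanned by the limits of the rescaled $Z_{j,l}$, see \cite{BE}. As before, $c_{j,l}/\eps\to0$ and the limit vanishes. This contradiction proves \eqref{linest}. By the Fredholm alternative, \eqref{lin} is uniquely solvable for every $\phi'$.

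Let $R_0=f(\sigma)-f(1)+\sum f(U_j)=f(\sigma)-L_0\sigma$. By \eqref{balance}, $|R_0|\lesssim(\rho+kr)\Gamma$ on the cores, and $|R_0|\lesssim\Gamma$ elsewhere. Thus $|G_0R_0|\lesssim\rho+1/k$. Since $f'$ is globally H\"older continuous with exponent $p-1$, the contraction principle gives $\phi_0$ with $\|\phi_0\|_{L^\infty}\lesssim\rho$. The bound on $c_{j,l}$ and the last inequality in \eqref{phi0} follow.

The map which sends $L_0\phi'$ to the solution $\phi$ of \eqref{lin} is symmetric in $L^2$ and bounded in $L^\infty$. It is therefore bounded in $L^1$, and so $\|\phi_0\|_{L^1}\lesssim\eta+\rho^{p-1}\|\phi_0\|_{L^1}$. Testing the equation with $\phi_0$ we get $\|\phi_0\|_0^2\lesssim\rho\int(\Gamma+|\phi_0|)\lesssim\rho\eta$.

Finally, $I_0''(\sigma)$ is represented on $\mathscr H_0$ by the identity minus a compact symmetric operator. An eigenfunction $\phi$ of $I_0''(\sigma)$ with small eigenvalue $\lambda$ is continuous and satisfies \eqref{lin} with $\phi'=\lambda\phi$. So $|\lambda|\gtrsim1$ by \eqref{linest}. Since $I_0''(Q)-I_0''(\sigma)=O(\rho^{p-1})$, the proof is complete.
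\end{proof}

\noindent
We set $\psi=Q-1$. Since $\|\psi\|_{L^1}\lesssim\eta$, elliptic estimates give $\psi=O(\eta)$ in $C^2$ on compact subsets of the open northern hemisphere. From \eqref{ints} and \eqref{phi0} we also get
\begin{equation}\label{ints2}
\int(S_i+|\phi_0|)\,r_i^{1-n}\lesssim\frac1k+\rho^{1-1/n}\eta^{1/n}\lesssim k^{-9/10},\qquad\int(1+S_i)\,r_i^{-n}\lesssim\log k.
\end{equation}

\begin{lemma}\label{force}
If $\partial$ is $\partial_{\alpha_i}$ or $\partial_{X_i^l}$, then $-I_0'(Q)[\partial U_i]=\beta\,\partial H+O(\eps k^{-9/10})$.
\end{lemma}
\begin{proof}
Since $L_0\partial U_i=f'(U_i)\partial U_i$ and $\int f(U_i)\partial U_i=0$, we have
\[
-I_0'(Q)[\partial U_i]=\int\Big(f(1)-\sum_{j\neq i}f(U_j)+N_i\Big)\partial U_i,\qquad N_i=f(Q)-f(1)+\sum_jf(U_j)-f'(U_i)(Q+U_i).
\]
On $A_i$ we have $|Q+U_i|\lesssim1$, and so $|N_i|\lesssim1$. Elsewhere $|N_i|\lesssim\Gamma+S+|\phi_0|+(kr_i)^{-4}$. As $|\partial U_i|\lesssim\eps r_i^{1-n}$, the contribution of $N_i$ is $O(\eps k^{-9/10})$ by \eqref{ints} and \eqref{ints2}.

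Next, $\int f(1)\partial U_i=\partial\int f(U_i)=\beta\,\partial a_i+O(\eps/k)$. Let $j\neq i$ and $d=|\xi_i-\xi_j|$. The function $f(U_j)\lesssim\eps k^{-4}r_j^{-n-2}$ is radial about $\xi_j$. We expand $\partial U_i$ to second order in the ball of radius $d/2$ about $\xi_j$, where the linear term integrates to zero, and use the pointwise bounds outside. This gives
\[
\int f(U_j)\partial U_i=\beta\,\partial(a_ia_jd^{2-n})+O(\eps^2k^{-4}d^{-n-1}\log k).
\]
The sum of these errors over $j$ is $O(\eps k^{-1}\log k)$.
\end{proof}

\noindent
We turn to $M$. Since $W\not\equiv0$, Aubin's inequality is strict. Hence the set $\mathscr M$ of positive solutions of least energy is nonempty and compact in $C^2(M)$; see \cite{LP}. Their energy $m_0$ is the infimum of $I$ on $\{u\neq0:I'(u)u=0\}$. These solutions may be degenerate, so we use the classical finite dimensional reduction.

\begin{lemma}\label{back}
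There are a finite sum $E$ of eigenspaces of $L_g$, with orthogonal projection $P$, and a smooth family of smooth positive functions $w(t)$, defined for $t$ near $P\mathscr M$ in $E$, with the following properties. We have $Pw(t)=t$, the form $I''(w(t))$ is coercive on $E^\perp$, and $\Phi(t)=I(w(t))$ satisfies $\nabla I(w(t))=\nabla\Phi(t)\in E$. In suitable coordinates $t=(\vartheta,s)$, with $\vartheta$ in an analytic manifold and $s\in\R$,
\[
\Phi(t)=\Phi_0(\vartheta)-s^2 .
\]
The function $\Phi_0\geq m_0$ is real analytic, and $\KK=\{\Phi_0=m_0\}$ is nonempty and compact.
\end{lemma}
\begin{proof}
Take $\tilde f\in C_c^\infty(\R)$ which equals $f$ near the set of values of the elements of $\mathscr M$. Let $E$ correspond to the eigenvalues not exceeding $2\sup|\tilde f'|$. The equation $w=t+(1-P)L_g^{-1}\tilde f(w)$ is solved by a contraction in $L^2$. Its solution $w(t)$ is continuous in $t$ with values in $C^0(M)$, and $w(Pu)=u$ for $u\in\mathscr M$. Near $P\mathscr M$ we may replace $\tilde f$ by $f$, and $w$ is analytic by the implicit function theorem. This proves the first assertions.

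For $t=Pu$, $u\in\mathscr M$, we have $\Phi''(t)[t,t]=\min_{\phi\in E^\perp}I''(u)[u+\phi,u+\phi]<0$. So near $P\mathscr M$ the set $\{\vartheta:\Phi'(\vartheta)\vartheta=0\}$ is an analytic hypersurface transversal to the rays. On it $I'(w)w=0$. Hence the restriction $\Phi_0$ of $\Phi$ is at least $m_0$, with equality exactly on $P\mathscr M$. The Morse lemma along the rays gives $s$.
\end{proof}

\noindent
We use conformal normal coordinates \cite[Theorem~5.1]{LP}, chosen smoothly in the base point as in \cite{EPV}. Thus $g_x=\Lambda_x^{4/(n-2)}g$ with $\Lambda_x(x)=1$, the curvature tensor of $g_x$ at $x$ is $W(x)$, and in normal coordinates $y$ of $g_x$ at $x$
\begin{equation}\label{normal}
\det g_x=1+O(|y|^{2n}),\qquad\Scal_{g_x}=O(|y|^2),\qquad\Delta\Scal_{g_x}(0)=-\tfrac16|W(x)|^2.
\end{equation}
Our parameters are $v$, a point $t$ in a compact neighborhood of $P\mathscr M$, and
\[
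z=(x,\e,\tau,\omega).
\]
Here $\e$ is an orthonormal frame at $x$, the number $\tau$ lies in a compact interval of $(0,\infty)$ to be chosen later, and $\omega\in\R^2$ satisfies $|\omega|<2$. We put $\mu=\sqrt{\tau\eta}\lesssim k^{-7/2}$. By $Y$ we always denote a vector of length at most one in the variables $(t,z)$, for a fixed metric. With $d=\dist_{g_x}(x,\cdot)$ and a small fixed $r_0$, we define
\[
U_z=\Lambda_x\,\chi(d/r_0)\Big(\frac{2\mu}{\mu^2+d^2}\Big)^\nu,\qquad w=w(t-PU_z),\qquad B=w+U_z,\qquad e_w=\nabla I(w)\in E.
\]

Next we transplant the crown. We identify $\S^n$ minus the north pole with $\R^n$ by stereographic projection, so that $\gamma$ is the unit circle of $\R^2\times\{0\}$. Let $O_\omega$ be the rotation of $\S^n$ by the angle $\arctan|\omega|$ which turns the direction $\omega$ towards the north pole. It maps $\gamma$ onto the circle $\gamma_\omega\subset\R^2\times\{0\}$ with center $\omega$ and radius $\sqrt{1+|\omega|^2}$. Let $C_z(y)=\exp^{g_x}_x(\mu\sum y_i\e_i)$ and $\hat g=\mu^{-2}C_z^*g_x$.

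At $y\in\gamma_\omega$ take the Euclidean orthonormal frame formed by the unit tangent $\dot\gamma$, the outer normal in $\R^2$ and the remaining coordinate vectors. Orthonormalize it for $\hat g$ and multiply it by $\hat g(\dot\gamma,\dot\gamma)^{1/2}$. This defines a linear map $A_y=\mathrm{id}+O(\mu^2)$ with
\begin{equation}\label{gauge}
A_y\dot\gamma=\dot\gamma,\qquad A_y^*\hat g=\hat g(\dot\gamma,\dot\gamma)\,|dy|^2 .
\end{equation}
For $y'$ normal to $\gamma_\omega$ at $y$ put $D_z(y+y')=y+y'+\chi(4|y'|)(A_yy'-y')$, and extend $D_z$ by the identity. Then $D_z-\mathrm{id}$ and its derivatives in $y$ and $z$ are $O(\eta)$. We define
\[
J_z=C_z\circ D_z\circ O_\omega,\qquad (T\phi)\circ J_z=\Big(\frac{dv_{g_0}}{J_z^*dv_g}\Big)^{1/2^*}\phi .
\]
The map $T=T_z$ preserves the $L^{2^*}$ norm. By conformal covariance, it transforms $L_g$ into the conformal Laplacian $L_0+\RR$ of the metric which is conformal to $J_z^*g$ and has volume form $dv_{g_0}$. We write this metric as $g_0(e^h\cdot,\cdot)$, where $h$ is symmetric and trace free.

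Let $\Omega_s=O_\omega^{-1}\{|y|<s\}$ and $\chi_s=\chi(|O_\omega\cdot|/s)$. On $\Omega_{6R}$ we have $\|h\|_{C^3}+\|\partial_Yh\|_{C^3}\lessapprox\eta$, and $h=0$ on $\gamma$ by \eqref{gauge}. Therefore both $\RR$ and $\partial_Y\RR$ are of the form
\begin{equation}\label{coef}
\phi\mapsto-\div(\mathfrak a\nabla\phi)+\mathfrak b\phi,\qquad|\mathfrak a|\lessapprox\eta\dist(\cdot,\gamma),\qquad|\nabla\mathfrak a|+|\mathfrak b|\lessapprox\eta .
\end{equation}
Our approximate solution is $B+\Psi$, where $\Psi=T(\chi_R\psi)$. We also set
\[
\zeta=T^{-1}B-1,\qquad\EE=L_gB-f(B)-L_ge_w,\qquad\kappa_1(x,\e)=-\frac{\beta\nu}6K,
\]
where $K$ is the sectional curvature of $W(x)$ in the plane spanned by $\e_1$ and $\e_2$.

To differentiate in the direction $Y$ we use a vector field $X$ on $M$ which equals $\partial_YJ_z\circ J_z^{-1}$ on $J_z\Omega_{3R}$. We cut off the part coming from $C_z$ by $\chi(d/2r_0)$, and the part coming from $D_z\circ O_\omega$ by $\chi(|y|/3R)$. The latter part is a quadratic polynomial in $y$ up to $O(\eta)$. Hence
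\begin{equation}\label{field}
|X|\lesssim1,\qquad|\nabla X|+\|\nabla^2X\|_{L^n}\lesssim R.
\end{equation}
With $\LL\phi=X\cdot\nabla\phi+\phi\div X/2^*$ we have $\partial_YT=-\LL T$ on $\Omega_{3R}$. The derivatives in the moving frame are
\[
\dot B=\partial_YB+\LL B,\qquad\dot\EE=\partial_Y\EE+X\cdot\nabla\EE+\EE\div X/q.
\]
We have $\dot B=T\partial_Y\zeta$ on $J_z\Omega_{3R}$ and $|\dot B|\lesssim RB$ on $M$.

\begin{lemma}\label{base}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\|\zeta\|_{C^1}+\|\partial_Y\zeta\|_{C^1}\lessapprox\eta$ on $\Omega_{6R}$, and
\[
\frac\beta{2\pi}\int_\gamma\partial_Y\zeta=\eta\,\partial_Y\big(\tau\kappa_1\sqrt{1+|\omega|^2}\big)+O(\mu^3).
\]
\item[(b)] $\|\EE\|_{L^q}+\|\dot\EE\|_{L^q}\lessapprox\mu^3$ and $\int|\dot\EE\Psi|\lessapprox\eta^3$.
\item[(c)] $\partial_YI(B)=\partial_Y(\Phi(t)-\eta^2\tau^2\kappa_2)+o(\eta^2)$. Here $\kappa_2=c_n|W(x)|^2$ if $n\geq11$ and $\kappa_2=c_n|W(x)|^2+16\beta\,w(t)(x)$ if $n=10$, with a constant $c_n>0$.
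\end{enumerate}
\end{lemma}
\begin{proof}
(a) The contribution of $w$ to $\zeta$ is $\lessapprox\mu^\nu\leq\mu^4$. The function $(T^{-1}U_z)^{2^*}$ is $\sqrt{\det\hat g}$ times the spherical Jacobian of $D_z$, which gives the bounds. On $\gamma$, by \eqref{gauge},
\[
T^{-1}U_z=\hat g(\dot\gamma,\dot\gamma)^{\nu/2}=1-\frac\nu6\mu^2K\,|y\wedge\dot\gamma|^2+O(\mu^3),
\]
where $y$ is the corresponding point of $\gamma_\omega$. This Taylor expansion can be differentiated in $z$. Let $\ell=\sqrt{1+|\omega|^2}$ and let $\theta$ be the angle between $y-\omega$ and $\omega$. Then $|y\wedge\dot\gamma|=\ell+|\omega|\cos\theta$, and the spherical length element is $d\theta/(\ell+|\omega|\cos\theta)$. So the mean of $|y\wedge\dot\gamma|^2$ is $\ell$.

(b) Put $\bar U=(\mu/(\mu^2+d^2))^\nu$. We have
\[
\EE=[L_gU_z-f(U_z)]+[f(w)+f(U_z)-f(w+U_z)].
\]
By \eqref{normal}, the Laplacian of $g_x$ agrees to high order with the Euclidean one on radial functions. So the first bracket is $O((\mu+d)^2\bar U)$. The second is $O(\min\{\bar U,\bar U^{p-1}\})$. In the moving frame the derivatives of $w$ and $U_z$ are $O(R)$ and $O(R\bar U)$, and the orders of vanishing in \eqref{normal} are preserved. Therefore
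\[
|\EE|+|\dot\EE|\lessapprox(\mu+d)^2\bar U+\min\{\bar U,\bar U^{p-1}\}.
\]
The $L^q$ norm of the right side is $\lessapprox\mu^4+\mu^{(n+2)/4}\lesssim\mu^3$. On the support of $\Psi$ the right side is $\lessapprox\mu^4\bar U^p$, and $\int\bar U^p|\Psi|\lesssim\|\psi\|_{L^1}\lesssim\eta$.

(c) We write
\[
I(B)=\big[I(w)+\inp{e_w}{U_z}\big]+I(U_z)-\int f(U_z)w-\int\big[\hat f(B)-\hat f(w)-\hat f(U_z)-f(w)U_z-f(U_z)w\big].
\]
All the following expansions hold with their $Y$-derivatives; in the last three terms one differentiates in the normal coordinates at $x$. Since $|PU_z|+|\partial_YPU_z|\lesssim\mu^\nu$, the first bracket is $\Phi(t)+O(\mu^{2\nu})$. By \eqref{normal}, up to $O(\mu^{n-2})$ only the scalar curvature term of $I(U_z)$ depends on $z$, and $I(U_z)=I_0(1)-c_n|W(x)|^2\mu^4+O(\mu^5)$. The third term is $-\beta(2\mu)^\nu w(t)(x)+O(\mu^{\nu+1})$. The last integrand and its derivative are $O(\min\{\bar U,\bar U^p\})$, and they contribute $O(\mu^{\nu+1})$. Since $\nu=4$ for $n=10$ and $\nu>4$ otherwise, (c) follows.
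\end{proof}

\noindent
Fix a cut-off function $\hat\chi$ on $\S^n$ which equals $1$ where the last coordinate is at most $1/10$, and $0$ where it is at least $1/5$. It equals $1$ on the supports of all the $b_{j,l}$, and its support lies in $\Omega_s$ for a fixed $s$.

\begin{lemma}\label{stress}
For $i\geq1$ we have
\[
\|\RR(\chi_R\psi)\|_{H^{-1}}+\|(\partial_Y\RR)(\chi_R\psi)\|_{H^{-1}}\lessapprox\rho\eta,\qquad
\Big|\int\chi_R\psi\,(\partial_Y\RR)(\chi_R\psi)\Big|\lessapprox\rho\eta^2,\qquad\Big|\int Q\,\RR(\hat\chi Z_{i,l})\Big|\lessapprox\eta^2.
\]
\end{lemma}
\begin{proof}
On $A_j$ we have $\dist(\cdot,\gamma)\lesssim|X_j|+1/k$ and $\int_{A_j}|\nabla S|^2\lesssim1$. Off the cores $|\nabla S|\lesssim k(kr)^{2-n}$. Hence
\[
\int\big(\dist(\cdot,\gamma)^2|\nabla\psi|^2+\psi^2\big)\lesssim\sum_j(|X_j|^2+k^{-2})+\eta\lesssim\rho^2,
\]
and the first estimate follows from \eqref{coef}.

For the other two we replace $h$ by $\chi_{3R}h$, which is defined on all of $\S^n$. For a bubble $U$, the integral $\int U(L_0+\RR)U$ is a constant times the total scalar curvature of $U^{4/(n-2)}g_0(e^h\cdot,\cdot)$. The volume form of this metric does not depend on $h$, and for $h=0$ the metric is Einstein. So the first variation in $h$ vanishes at $h=0$, for every bubble $U$. We differentiate this identity with respect to the bubble as well, and we estimate the terms which are at least quadratic in $h$. This gives
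\[
\Big|\int U_i\RR Z_{i,l}\Big|\lessapprox\eta^2,\qquad
\Big|\int U_j(\partial_Y\RR)U_j\Big|\lessapprox\eta^2\int\big(\dist(\cdot,\gamma)^2|\nabla U_j|^2+U_j^2\big)\lesssim\eta^2(|X_j|^2+k^{-4}).
\]
Inserting the cut-off functions changes each integral by $\lessapprox\eta\eps^2$.

It remains to estimate the mixed terms. By \eqref{coef}, both $\RR(\hat\chi Z_{j,l})$ and $(\partial_Y\RR)(\chi_RU_j)$ are $\lessapprox\eta\eps(\rho+r_j)r_j^{-n}$ in absolute value. By \eqref{ints2}, the integral of this function against $S_j+|\phi_0|$ is $\lessapprox\rho\eta\eps$, and against $1$ it is $\lessapprox\eta\eps$. The term which is quadratic in $\phi_0$ is $\lessapprox\eta\|\phi_0\|_0^2\lesssim\rho\eta^2$. Since $k\eps=\eta$, both estimates follow.
\end{proof}

\noindent
We consider the affine space of all $u\in H^1(M)$ such that
\begin{equation}\label{constr}
Pu=t,\qquad\CC_{j,l}:=\int b_{j,l}\big(T^{-1}(u-B)+S\big)=0\quad\text{for all $j\geq0$ and $l$.}
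\end{equation}

\begin{proposition}\label{reduce}
The restriction of $I$ to \eqref{constr} has a critical point $u=B+\Psi+\phi$, of class $C^1$ in $(t,z,v)$, with $\|\phi\|\lesssim\eta R^{-\nu}$. It satisfies
\begin{equation}\label{mult}
I'(u)[\phi']=\sum\hat c_{j,l}\int b_{j,l}T^{-1}\phi'+\inp e{\phi'}\qquad\text{for all $\phi'\in H^1(M)$,}
\end{equation}
where $e\in E$, $|e|\lesssim|d\Phi(t)|+\eta$ and $|\hat c_{j,l}|\lesssim\eta$ for $j\geq1$.
\end{proposition}
\begin{proof}
We first estimate the error. Transported to the sphere, $L_g\Psi-f(B+\Psi)+f(B)$ becomes
\[
\RR(\chi_R\psi)+\big[L_0(\chi_R\psi)-f(1+\chi_R\psi)+f(1)\big]+O(|\zeta||\chi_R\psi|^{p-1}).
\]
The bracket differs from $\sum c_{j,l}b_{j,l}$ by a function of size $O(\eta R^2)$ supported in a cap of radius $O(1/R)$. Its $L^q$ norm is $O(\eta R^{-\nu})$. Since $q(p-1)<1$, the last term has $L^q$ norm $\lessapprox\eta\|\psi\|_{L^1}^{p-1}\lesssim\eta^p$. By Lemmas~\ref{base}(b) and \ref{stress},
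\begin{equation}\label{error}
\Big\|I'(B+\Psi)-\sum c_{j,l}\int b_{j,l}T^{-1}(\cdot)-\inp{e_w}\cdot\Big\|\lesssim\eta R^{-\nu}.
\end{equation}

Next we show that $I''(B+\Psi)$ is uniformly nondegenerate on the tangent space $\mathscr H$ of \eqref{constr}. Take logarithmic cut-off functions with $\chi^1+\chi^2=1$, $\chi^1=1$ for $d\leq\mu^{2/3}$, $\chi^1=0$ for $d\geq\mu^{1/3}$, and $\|\nabla\chi^1\|_{L^n}\to0$. They can be moved from one argument of $I''$ to the other at the cost of a form of norm $o(1)$. On the support of $\chi^1$ the metric is Euclidean up to $o(1)$, and $B+\Psi-TQ\to0$ in $L^{2^*}$. On the support of $\chi^2$ we have $B+\Psi-w\to0$ in $L^{2^*}$.

Let $\phi\in\mathscr H$ with $\|\phi\|=1$. Then $T^{-1}(\chi^1\phi)\in\mathscr H_0$ and $P(\chi^2\phi)=o(1)$. By Proposition~\ref{crown} and Lemma~\ref{back}, there are $c>0$ and $\phi'\in\mathscr H_0$ with $\|\phi'\|_0=1$ such that
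\[
I''(B+\Psi)[\phi,\chi^1T\phi']\geq c\|\chi^1\phi\|-o(1),\qquad I''(B+\Psi)[\phi,\chi^2\chi^2\phi]\geq c\|\chi^2\phi\|^2-o(1).
\]
Both test functions are bounded and have projection $o(1)$ on $E$. They belong to $\mathscr H$ after we subtract elements of $\chi^2E$ of norm $o(1)$. This proves the nondegeneracy.

In the same way $B+\Psi$ satisfies \eqref{constr} after a correction of norm $O(|P\Psi|)=O(\eta^2)$. Moreover $\|I''(u_1)-I''(u_2)\|\lesssim\|u_1-u_2\|^{p-1}$ for all $u_1,u_2$. The contraction principle now gives $u$, which is unique in a ball of fixed radius about $B+\Psi$. The constraints are smooth in the parameters, so $u$ is $C^1$ by the implicit function theorem. Finally we subtract \eqref{error} from \eqref{mult}, and we test with $\chi^2E$ and with $T(\chi(|\cdot-\xi_j|/m_j)Z_{j,l})$. This gives $|e-e_w|+|\hat c_{j,l}-c_{j,l}|\lesssim\eta$.
\end{proof}

\noindent
By elliptic regularity $u\in C^2(M)$. We set $F(t,z,v)=I(u)$. By \eqref{mult},
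\begin{equation}\label{dF}
dF=\inp e{dt}-\sum\hat c_{j,l}\,d\CC_{j,l},
\end{equation}
where $\CC_{j,l}$ is differentiated in the parameters with $u$ held fixed.

\begin{lemma}\label{natural}
If $(t,z,v)$ is a critical point of the restriction of $F$ to $\{v\in\VV\}$, then $I'(u)=0$.
\end{lemma}
\begin{proof}
By \eqref{dF} it suffices to show that the differential of $(\CC_{j,l})$ in the variables $z$ and $v\in\VV$ is onto. Consider the variations of $x$ of size $O(\mu)$ and those of $\e,\tau,\omega$ of size $O(1)$. On the support of $\hat\chi$, the field $J_z^*X$ is a conformal Killing field $X_0$ of $\S^n$ up to $O(\mu)$ in $C^1$. Let $\LL_0$ be the operator on $\S^n$ associated with $X_0$, as $\LL$ is with $X$. It acts on each bubble by varying its parameters.

The variations of $x$ and $\tau$ give translations and dilations, for which $\LL_01$ runs through the span of the $Z_{0,l}$. The variations of $\e$ and $\omega$ give rotations, for which $\LL_01=0$. These rotations produce all the infinitesimal motions of the parametrized great circle $\gamma$. Indeed, $O_\omega$ gives the two unit vectors spanning $\gamma$ the heights $\omega/\sqrt{1+|\omega|^2}$, and $O(n)$ acts transitively on the orthonormal pairs with these heights. The motions of $\gamma$ are exactly the Fourier modes missing from $\VV$. Since $\max|X_j|\to0$, any variation of $v$ with bounded components can be brought into $\VV$ by such a rotation of size $O(1)$.

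Therefore, given numbers $|\lambda_{j,l}|\leq1$, there are a variation of $z$ as above and $\dot v\in\VV$ with bounded components such that
\[
\LL_0\sigma-\partial_v\sigma[\dot v]=\sum\lambda_{j,l}Z_{j,l}.
\]
We have $\CC_{j,l}=\int b_{j,l}(T^{-1}u-\sigma-\zeta)$. For $j\geq1$ the first derivatives of $b_{j,l}$, in space and in $v$, have $L^q$ norm $O(k^2)$, and $T^{-1}u-\sigma$ has $L^{2^*}$ norm $O(\eta)$ on its support. For $j=0$ these norms are $O(1)$ and $O(\rho)$. After an integration by parts, the variation of $\CC_{i,l'}$ is
\[
\sum_{j,l}\lambda_{j,l}\int b_{i,l'}Z_{j,l}+O(k^2\mu+\rho).
\]
The blocks $j=i$ are uniformly positive definite, and the terms with $j\neq i$ add up to $O(\eta)$. Since $k^2\mu\to0$, the differential is onto.
\end{proof}

\noindent
We come to the main estimates. We define
\[
\GG(t,z)=\tau\,\kappa_1(x,\e)\sqrt{1+|\omega|^2}-\tau^2\kappa_2(t,x).
\]

\begin{proposition}\label{deriv}
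For $v\in\VV$ with $|v|<2\rho$, the gradient of $F$ along $\VV$ and the derivatives of $F$ in $(t,z)$ satisfy
\begin{align}
\nabla_vF&=\beta\eps\,(Av+o(\rho)),\label{dv}\\
\partial_YF&=\partial_Y(\Phi+\eta^2\GG)+o(\eta^2+|d\Phi|).\label{dz}
\end{align}
\end{proposition}
\begin{proof}
Let $\partial$ be as in Lemma~\ref{force}, so that $\partial U_i$ is $O(k^2)$ times one of the functions $Z=Z_{i,l}$. In \eqref{dF} the terms containing $\partial b_{i,l}$ are $O(k^2\eta^2)$. Also $|\inp e{T(\hat\chi Z)}|\lesssim\mu^{n/q}\lesssim\eta^3$. So by \eqref{mult}
\[
\partial F=-I'(u)[T(\hat\chi\,\partial U_i)]+O(k^2\eta^2).
\]
On the support of $\hat\chi$ we have $T^{-1}u=Q+\phi_1$, where $\phi_1=\zeta+T^{-1}\phi$ has $H^1$ norm $\lessapprox\eta$. Since $I_0'(Q)[\hat\chi Z]=I_0'(Q)[Z]$,
\begin{multline*}
I'(u)[T(\hat\chi Z)]-I_0'(Q)[Z]=\int(Q+\phi_1)\RR(\hat\chi Z)+\int\phi_1(L_0-f'(U_i))(\hat\chi Z)\\
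-\int\big(f(Q+\phi_1)-f(Q)-f'(U_i)\phi_1\big)\hat\chi Z.
\end{multline*}
The first integral is $\lessapprox\eta^2$ by Lemma~\ref{stress}. The second involves only derivatives of $\hat\chi$ and is $\lessapprox\eta\eps$. Since $p\leq2$, we have $|f'(s)-f'(U_i)|\lesssim U_i^{p-2}|s+U_i|$ for all $s\in\R$. So the third integral is at most
\[
C\int\hat\chi\,U_i^{p-1}(1+S_i+|\phi_1|)|\phi_1|\lessapprox\eta\,\|U_i^{p-1}(1+S_i)\|_{L^q}+\eta^2\lesssim\eta k^{-4}.
\]
Here we used that $\|U_i^{p-1}\|_{L^q}+\|U_j\|_{L^q}\lesssim k^{-4}$, and that $U_i^{p-1}\lesssim(k|\xi_i-\xi_j|)^{-4}$ on $A_j$. As $k^2\cdot\eta k^{-4}=\eps/k$, Lemma~\ref{force} gives $\partial F=\beta\,\partial H+O(\eps k^{-9/10})$. The error in the gradient is therefore $O(\eps k^{-2/5})$, and \eqref{dv} follows from Lemma~\ref{hess}.

To prove \eqref{dz}, put $\Theta=u-B=\Psi+\phi$. By \eqref{constr}, $P\Theta=0$ and $\int b_{j,l}T^{-1}(\partial_Y\Theta+\LL\Theta)=0$. Hence, by \eqref{mult},
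\[
\partial_YF=I'(u)[\partial_YB-\LL\Theta]+\inp e{\LL\Theta}.
\]
The first term is the derivative of
\[
I(B+\Theta)=I(B)+\int\EE\Theta+\inp{e_w}\Theta+\frac12\|\Theta\|^2-\int\big(\hat f(B+\Theta)-\hat f(B)-f(B)\Theta\big)
\]
when $\Theta$ is transported by the flow of $-\LL$. The last integrand is homogeneous of degree $2^*$, so its integral is unchanged when $B$ and $\Theta$ are transported together. Writing $N(B,\Theta)=f(B+\Theta)-f(B)-f'(B)\Theta$, we obtain the identity
\begin{equation}\label{moving}
\partial_YF=\partial_YI(B)+\inp{e-e_w}{\LL\Theta}+\int\dot\EE\Theta-\inp\Theta{\LL\Theta}-\int N(B,\Theta)\dot B .
\end{equation}
After an integration by parts, the second term is $O((|e|+|e_w|)R\|\Theta\|_{L^1})=o(\eta^2+|d\Phi|)$. The third is $o(\eta^2)$ by Lemma~\ref{base}(b).

By \eqref{field} and an integration by parts, the quadratic form $-\inp\Theta{\LL\Theta}$ has norm $O(R)$ on $H^1(M)$. If one of the two arguments of the associated symmetric form is supported in $J_z\Omega_{3R}$, then $T$ transforms this form into that of $\frac12\partial_Y\RR$. By Lemma~\ref{stress}, the terms of $\inp\Theta{\LL\Theta}$ which contain $\Psi$ are $\lessapprox\rho\eta^2$. The remaining term is $O(R\|\phi\|^2)=O(\eta^2R^{1-2\nu})$.

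It remains to compute the last term of \eqref{moving}. Outside $J_z\Omega_{3R}$ we have $\Theta=\phi$ and $|N\dot B|\lesssim RB^{p-1}\phi^2$, which again contributes $O(R\|\phi\|^2)$. The rest is
\[
-\int_{\Omega_{3R}}N(1+\zeta,\chi_R\psi+\tilde\phi)\,\partial_Y\zeta,\qquad\tilde\phi=T^{-1}\phi .
\]
The function $|N+\sum f(U_j)|$ is $O(S+\Gamma|\tilde\phi|+|\tilde\phi|^p)$ on the cores, and $O(S^p+|\phi_0|^p+|\tilde\phi|^p)$ elsewhere. Its integral is
\[
O\big(k^{1-n}+k^{(1-n)/q}\eta+\eta^p+\rho^{p-1}\eta\big)=O(\rho^{p-1}\eta).
\]
By Lemma~\ref{base}(a), the last term of \eqref{moving} therefore equals
\[
\beta\sum_ja_j\,\partial_Y\zeta(\xi_j)+o(\eta^2)=\frac{\beta\eta}{2\pi}\int_\gamma\partial_Y\zeta+o(\eta^2)=\eta^2\partial_Y\big(\tau\kappa_1\sqrt{1+|\omega|^2}\big)+o(\eta^2).
\]
Together with Lemma~\ref{base}(c), this proves \eqref{dz}.
\end{proof}

\section{Proof of Theorem~\ref{mainthm} concluded}

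\noindent
Under either assumption of the theorem, $\kappa_2$ is bounded below by a positive constant. A nonzero Weyl tensor is trace free, so it has a negative sectional curvature. Hence $\kappa_1$ is positive somewhere. Taking $\tau_*$ small, we find $z_*=(x_*,\e_*,\tau_*)$ and $c_*>0$ such that $\GG(t,z_*,\omega)\geq2c_*$ for all $t$ and $\omega$. On the set $\{\GG\geq c_*,\ |\omega|\leq1\}$ we have $\tau\kappa_1\geq c_*/2$, and $\tau$ stays in a compact subset of $(0,\infty)$. We choose the range of $\tau$ so that it contains this subset in its interior. On the same set,
\begin{equation}\label{omega}
\nabla_\omega\GG=\frac{\tau\kappa_1}{\sqrt{1+|\omega|^2}}\,\omega\qquad\text{with}\qquad\frac{\tau\kappa_1}{\sqrt{1+|\omega|^2}}\geq\frac{c_*}{4}.
\end{equation}

We need the existence of Thom stratifications for analytic functions, see \cite{KP}, in the following form. The set $\KK$ is a finite union of analytic submanifolds $\KK_i$ such that, whenever $\vartheta_j\to\vartheta\in\KK_i$ and $d\Phi_0(\vartheta_j)\neq0$, every limit of $d\Phi_0(\vartheta_j)/|d\Phi_0(\vartheta_j)|$ vanishes on $T_\vartheta\KK_i$. By Sard's theorem we can choose $\bar c\in(c_*,2c_*)$ which is a regular value of $\GG$ on each of the manifolds $\{\vartheta\in\KK_i,\ s=0,\ \omega=0\}$.

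We claim that there are $\delta,c>0$ such that
\begin{equation}\label{thom}
\big|d\GG+\lambda_1d\Phi_0+\lambda_2ds+\lambda_3d|\omega|^2\big|\geq c\qquad\text{for all $\lambda_1,\lambda_2\in\R$ and $\lambda_3\geq0$,}
\end{equation}
at every point where $\GG=\bar c$, $|\omega|\leq1$, $\Phi_0\leq m_0+\delta$ and $|s|\leq\delta$. Otherwise the left side tends to zero along a convergent sequence of such points with $\delta\to0$. The limit has $s=0$ and $\vartheta\in\KK_i$ for some $i$, and $\omega=0$ by \eqref{omega}. The covectors $\lambda_1d\Phi_0$ converge, and their limit vanishes on $T_\vartheta\KK_i$. This contradicts the choice of $\bar c$. Decreasing $\delta$, we may assume that $\{\Phi_0\leq m_0+\delta\}$ is compact and that $m_0+\delta$ is a regular value of $\Phi_0$.

We write $v=v^++v^-$ according to the positive and negative spectral subspaces of $A$ in $\VV$, and we define the compact sets
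\begin{align*}
\DD&=\big\{(t,z,v):\ \GG\geq\bar c,\ |\omega|\leq1,\ \Phi_0\leq m_0+\delta,\ |s|\leq\delta,\ |v^+|\leq\rho,\ |v^-|\leq\rho\big\},\\
\DD^-&=\big\{(t,z,v)\in\DD:\ \GG=\bar c\ \text{ or }\ |s|=\delta\ \text{ or }\ |v^-|=\rho\big\}.
\end{align*}
With the six inequalities which define $\DD$ we associate, in the same order, the functions
\[
g_1=\GG,\qquad g_2=|\omega|^2,\qquad g_3=\Phi_0,\qquad g_4=-s^2,\qquad g_5=|v^+|^2,\qquad g_6=-|v^-|^2.
\]
We call $g_i$ \emph{active} at a point if the corresponding inequality is an equality there. Let $k$ be large, and suppose that $F$, restricted to $\{v\in\VV\}$, has no critical point in $\DD$.

We show that at no point of $\DD$ is there a nontrivial relation
\begin{equation}\label{relation}
\ell_0\,dF+\sum_{i=1}^6\ell_i\,dg_i=0,\qquad\ell_i\geq0,
\end{equation}
in which only active $g_i$ occur. If $g_5$ is active, we evaluate \eqref{relation} on $v^+$, and \eqref{dv} gives $\ell_5=0$. In the same way $\ell_6=0$. Put
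\[
\ell=\ell_0\eta^2+\ell_1,\qquad\Xi=(\ell_0+\ell_3)\,d\Phi_0-(\ell_0+\ell_4)\,d(s^2).
\]
Then $\ell_0|d\Phi|\lesssim|\Xi|$, and \eqref{dz} gives
\[
\ell\,d\GG+\Xi+\ell_2\,d|\omega|^2=o(\ell+|\Xi|).
\]
The $t$-component shows that $|\Xi|\lesssim\ell$. If $\ell=0$, all the $\ell_i$ vanish. So $\ell>0$, and we divide by $\ell$. By \eqref{thom}, $g_1$ is not active, and thus $\ell=\ell_0\eta^2$. By \eqref{omega} we have $\omega=o(1)$, so $g_2$ is not active. Finally $|d\Phi|\lesssim\eta^2$, so $g_3$ and $g_4$ are not active. The relation reduces to $dF=0$, which we have excluded.

By separation of convex sets, at each point of $\DD$ there is a vector on which $dF$ and all the active $dg_i$ are negative. A partition of unity gives a smooth vector field with this property near $\DD$. It points inwards where $g_2$, $g_3$ or $g_5$ is active, and its trajectories leave $\DD$ at once from every point of $\DD^-$. Since $F$ decreases at a definite rate, every trajectory reaches $\DD^-$ in finite time. This time depends continuously on the initial point, because the crossing is transversal. As in Wa\.zewski's principle \cite{waz}, we obtain a homotopy $h_\lambda:\DD\to\DD$, $0\leq\lambda\leq1$, with
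\[
h_0=\mathrm{id},\qquad h_1(\DD)\subset\DD^-,\qquad h_\lambda=\mathrm{id}\quad\text{on $\DD^-$.}
\]

We conclude by a degree argument similar to Coron's. The role of the barycenter is played by
\[
\Pi(t,z,v)=\big((x,\e,\tau),s,v^-\big).
\]
By the choice of $z_*$, the point $o=(z_*,0,0)$ does not belong to $\Pi(\DD^-)$. Fix $\vartheta_0\in\KK$ and let
\[
\Sigma=\DD\cap\{\vartheta=\vartheta_0,\ \omega=0,\ v^+=0\}.
\]
Then $\Pi$ identifies $\Sigma$ with a compact neighborhood of $o$ in the target manifold, and the boundary of this neighborhood corresponds to points of $\DD^-$. The maps $\Pi\circ h_\lambda|_\Sigma$ agree on that boundary. Their degree modulo $2$ at $o$ is $1$ for $\lambda=0$, and it is $0$ for $\lambda=1$, because then $o$ is omitted. This is a contradiction.

Hence $F$ has a critical point in $\DD$ for every large $k$. By Lemma~\ref{natural}, the corresponding function $u_k=B+\Psi+\phi$ solves $L_gu_k=f(u_k)$. On the support of $\chi_0$ we have $T^{-1}u_k\to1$ in $L^{2^*}$, so $u_k^+\neq0$. On each of the $k$ disjoint balls $\{|\cdot-\xi_j|\leq m_j\}$ we have $T^{-1}u_k=-U_j+O(1)+T^{-1}\phi$. Therefore $\int_M|u_k^-|^{2^*}\gtrsim k$. After multiplication by a fixed constant, the $u_k$ are the required solutions of \eqref{yamabe}.
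\qed

\bigskip

\begin{thebibliography}{99}

\bibitem{AH}
{\sc B.\ Ammann, E.\ Humbert},
The second Yamabe invariant,
{\em J.\ Funct.\ Anal.} {\bf 235} (2006), 377--412.

\bibitem{BE}
{\sc G.\ Bianchi, H.\ Egnell},
A note on the Sobolev inequality,
{\em J.\ Funct.\ Anal.} {\bf 100} (1991), 18--24.

\bibitem{CF}
{\sc M.\ Clapp, J.C.\ Fern\'andez},
Multiplicity of nodal solutions to the Yamabe problem,
{\em Calc.\ Var.\ Partial Differential Equations} {\bf 56} (2017), arXiv:1612.02102.

\bibitem{CPT}
{\sc M.\ Clapp, A.\ Pistoia, H.\ Tavares},
Yamabe systems, optimal partitions, and nodal solutions to the Yamabe equation,
arXiv:2106.00579.

\bibitem{coron}
{\sc J.-M.\ Coron},
Topologie et cas limite des injections de Sobolev,
{\em C.R.\ Acad.\ Sci.\ Paris} {\bf 299} (1984), 209--212.

\bibitem{DMPP}
{\sc M.\ del Pino, M.\ Musso, F.\ Pacard, A.\ Pistoia},
Large energy entire solutions for the Yamabe equation,
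{\em J.\ Differential Equations} {\bf 251} (2011), 2568--2597.

\bibitem{ding}
{\sc W.Y.\ Ding},
On a conformally invariant elliptic equation on $\R^n$,
{\em Comm.\ Math.\ Phys.} {\bf 107} (1986), 331--335.

\bibitem{EPV}
{\sc P.\ Esposito, A.\ Pistoia, J.\ V\'etois},
The effect of linear perturbations on the Yamabe problem,
{\em Math.\ Ann.} {\bf 358} (2014), 511--560.

\bibitem{FP}
{\sc J.C.\ Fern\'andez, J.\ Petean},
Low energy nodal solutions to the Yamabe equation,
{\em J.\ Differential Equations} {\bf 268} (2020), 6576--6597.

\bibitem{KP}
{\sc K.\ Kurdyka, A.\ Parusi\'nski},
$w_f$-stratification of subanalytic functions and the \L ojasiewicz inequality,
{\em C.R.\ Acad.\ Sci.\ Paris} {\bf 318} (1994), 129--133.

\bibitem{LP}
{\sc J.M.\ Lee, T.H.\ Parker},
The Yamabe problem,
{\em Bull.\ Amer.\ Math.\ Soc.} {\bf 17} (1987), 37--91.

\bibitem{LS}
{\sc Y.\ Li, L.\ Sun},
Planar doubling nodal solutions to the Yamabe equation with maximal rank,
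arXiv:2604.02978.

\bibitem{MW}
{\sc M.\ Musso, J.\ Wei},
Nondegeneracy of nodal solutions to the critical Yamabe problem,
{\em Comm.\ Math.\ Phys.} {\bf 340} (2015), 1049--1107.

\bibitem{PR}
{\sc B.\ Premoselli, F.\ Robert},
One-bubble nodal blow-up for asymptotically critical stationary Schr\"odinger-type equations,
{\em J.\ Funct.\ Anal.} {\bf 288} (2025).

\bibitem{PV1}
{\sc B.\ Premoselli, J.\ V\'etois},
Sign-changing blow-up for the Yamabe equation at the lowest energy level,
{\em Adv.\ Math.} {\bf 410} (2022), arXiv:2206.08770.

\bibitem{PV2}
{\sc B.\ Premoselli, J.\ V\'etois},
Nonexistence of minimizers for the second conformal eigenvalue near the round sphere in low dimensions,
{\em J.\ Differential Geom.}, to appear, arXiv:2408.07823.

\bibitem{SSS}
{\sc S.\ Secchi, N.\ Shioji, M.\ Squassina},
Coron problem for fractional equations,
{\em Differential Integral Equations} {\bf 28} (2015), 103--118.

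\bibitem{waz}
{\sc T.\ Wa\.zewski},
Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires,
{\em Ann.\ Soc.\ Polon.\ Math.} {\bf 20} (1947), 279--313.

\end{thebibliography}
\end{document}
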